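\documentclass[twoside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{Positivity and free boundary regularity for the biharmonic Alt-Caffarelli problem under Navier boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider minimisers of $\int_\Omega(|\Delta u|^2+1_{\{u\neq0\}})\dd x$ in $\Omega\subset\R^n$ under Navier boundary conditions with nonnegative data. We prove that they are nonnegative and subharmonic, and that their free boundary is a real analytic hypersurface outside a closed set of Hausdorff dimension at most $n-3$. In the plane there are no singular points at all, and in $\R^3$ they are isolated. An explicit minimiser shows that singular points do occur in $\R^3$.\\
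\emph{AMS 2020 Subject Classification.} Primary 35R35, 31B30, Secondary 35B09, 49J40.\\
\emph{Keywords.} Alt-Caffarelli problem, Biharmonic operator, Obstacle problem, Singular set.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded $C^2$-smooth domain and let $\varphi\in H^2(\Omega)$. As a fourth order counterpart of the problem of Alt and Caffarelli \cite{AC}, Grunau and M\"uller proposed in \cite{GM} to minimise
\[
F(u)=\int_\Omega\left(|\Delta u|^2+1_{\{u\neq0\}}\right)\dd x
\qquad\mbox{on}\qquad
\N:=\{v\in H^2(\Omega):v-\varphi\in H^1_0(\Omega)\}
\]
(Navier conditions) or on $\varphi+H^2_0(\Omega)$ (Dirichlet conditions). They showed that minimisers exist, lie in $C^{1,\alpha}(\Omega)$, and may vanish on large sets. Since no maximum principle is at hand, they expected that minimisers with positive data might oscillate near this flat set, and left the matter open. The same question of sign motivates the recent work \cite{Mu} on a related linear problem.

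The regularity of the function $u$ is now understood: De Philippis, Hirsch and Nahon \cite{DHN} proved the optimal interior $C^{1,1}$-bound. Much less is known about the free boundary. For $n=2$, Lamboley and Nahon \cite{LN} combined a monotonicity formula from \cite{DKV} with an epiperimetric inequality. They showed that the free boundary consists of analytic arcs, corners, nodal points, and further points of density one. Among the latter are the \emph{junction points}, whose structure they left open. The monotonicity formula is two-dimensional. For $n\ge3$ some global minimisers were identified in \cite{GM2}, but to our knowledge no bound for the dimension of the singular set was available.

We answer both questions, in every dimension, for the Navier problem with arbitrary data $\varphi\ge0$. Our results are the following.

\begin{flushleft}\textbf{I. Positivity.}\end{flushleft}
Minimisers do not oscillate: one has $u\ge0$ and $0\le\Delta u\le1$. Moreover, $u$ solves a second order obstacle problem with a superharmonic right-hand side. See Theorem~\ref{thm:pos}.

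\begin{flushleft}\textbf{II. Analyticity of the free boundary up to codimension three.}\end{flushleft}
The free boundary has locally finite $\Ha^{n-1}$-measure and is analytic outside a closed set of dimension at most $n-3$. See Theorem~\ref{thm:reg}.

\begin{flushleft}\textbf{III. Full regularity in the plane.}\end{flushleft}
For $n=2$ none of the singularities listed in \cite{LN} occurs. For strictly positive data the flat set is bounded by finitely many disjoint closed analytic curves. See Corollary~\ref{cor:plane}.

\begin{flushleft}\textbf{IV. Three is the critical dimension.}\end{flushleft}
In $\R^3$ singular points are isolated, and there is a minimiser whose free boundary consists of two touching spheres. See Theorem~\ref{thm:example}.

\medskip
The reduction in I does not by itself give II or III. In the obstacle problem the singular set may have dimension $n-1$, and planar free boundaries may have cusps. Every solution of $\Delta u=1_{\{u>0\}}$, $u\ge0$, even minimises $F$ under its own \emph{Dirichlet} conditions, by \eqref{eq:cal} below. So II and III are false in that setting. The Navier condition forces $k:=1-\Delta u$ to be strictly positive in $\{u>0\}$. Perturbing $u$ in the direction of $k$ yields a stability inequality (Lemma~\ref{lem:stab}), and this inequality removes the singularities of codimension one and two. We have to leave open the partial regularity in $n\ge3$ for Dirichlet conditions and for sign-changing data.

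Several ideas come from elsewhere. The completion of the square in \eqref{eq:cal} underlies the minimality proofs in \cite{GM2}. It turns our problem into one of optimal control of the obstacle problem. In that language Lemma~\ref{lem:first} is a strong stationarity condition as in \cite{MP}; for second order conditions see \cite{CW}. Lemma~\ref{lem:mp} and Section~\ref{sec:blow} adapt the methods of Caffarelli \cite{Ca}, Weiss \cite{We} and Monneau \cite{Mo}. The use of higher order blow-ups follows \cite{FS,FRS}. Lemma~\ref{lem:cubic} was inspired by the frequency gap of Franceschini and Savin \cite{FrS} for the thin obstacle problem.

\section{Positivity, basic properties, and regularity of minimisers}

Throughout, $\varphi\ge0$ on $\partial\Omega$ in the sense of traces, and $u$ is any minimiser of $F$ on $\N$. From \cite[Theorems 1 and 2]{GM} we take that $u$ exists, lies in $C^1(\Omega)$, and is biharmonic outside $\{u=|\nabla u|=0\}$. We write
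\[
\Omega_+:=\{u>0\},\qquad K:=\{u=0\},\qquad \Gamma:=\Omega\cap\partial\Omega_+ ,\qquad
f:=\begin{cases}\Delta u&\mbox{in }\Omega_+,\\ 1&\mbox{in }\Omega\setminus\Omega_+,\end{cases}
\qquad k:=1-f .
\]

\begin{theorem}[Positivity]\label{thm:pos}
One has $u\ge0$ and
\begin{equation}\label{eq:pde}
\Delta u=f\,1_{\Omega_+}=1-k-1_K\qquad\mbox{a.e. in }\Omega .
\end{equation}
The function $k$ agrees a.e.\ with a subharmonic function, $0\le k\le1$, and $k$ is harmonic and strictly positive in $\Omega_+$. If $\varphi\ge c>0$ on $\partial\Omega$, then $K$ is a compact subset of $\Omega$.
\end{theorem}

We call $x_0\in\Gamma$ \emph{regular} if, near $x_0$, the set $\Gamma$ is a real analytic hypersurface, $\Omega_+$ is one of its two sides, and $u|_{\Omega_+}$ is smooth up to $\Gamma$ with $\Delta u=1$ there. The other points of $\Gamma$ form the \emph{singular set} $\Sigma$, which is closed in $\Omega$.

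\begin{theorem}[Regularity of the free boundary]\label{thm:reg}
The set $\Sigma$ is empty if $n=2$, it is discrete in $\Omega$ if $n=3$, and $\dim_{\Ha}\Sigma\le n-3$ if $n\ge4$. Moreover, $\Ha^{n-1}(\Gamma\cap D)<\infty$ for every compact $D\subset\Omega$.
\end{theorem}

The proof is completed at the end of Section~\ref{sec:sing}. The two theorems have an immediate consequence.

\begin{corollary}\label{cor:plane}
If $n=2$ and $\varphi\ge c>0$ on $\partial\Omega$, then $K$ is the closure of its interior and is bounded by finitely many disjoint analytic Jordan curves.
\end{corollary}

\begin{remark}
By Theorem~\ref{thm:pos}, imposing the constraint $v\ge0$ changes neither the infimum nor the minimisers. So our results also cover this \emph{adhesive obstacle problem}, which is considered in \cite{DKV}.
\end{remark}

\subsection{Competitors from the obstacle problem}

Since $\Delta v=0$ a.e.\ on $\{v=0\}$ for $v\in H^2(\Omega)$, we have
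\begin{equation}\label{eq:cal}
F(v)=\int_{\{v\ne0\}}(\Delta v-1)^2\dd x+2\int_\Omega\Delta v\dd x .
\end{equation}
For $g\in L^2(\Omega)$ let $u_g$ be the minimiser of $\int_\Omega(\frac12|\nabla v|^2+gv)\dd x$ among all $v\ge0$ with $v-\varphi\in H^1_0(\Omega)$. The Lewy-Stampacchia inequality $\min(g,0)\le\Delta u_g\le g$ (see \cite{Ro}) and elliptic regularity give $u_g\in\N$, and
\[
\Delta u_g=g-\lambda_g,\qquad\lambda_g:=g\,1_{\{u_g=0\}}\ge0 .
\]
Hence \eqref{eq:cal} yields
\begin{equation}\label{eq:comp}
F(u)\le F(u_g)\le\int_\Omega(g-1)^2\dd x+2\int_\Omega\Delta u_g\dd x .
\end{equation}

\begin{lemma}\label{lem:comp}
If $v\in\N$ and $\Delta v\ge g$ a.e.\ on $\{v>0\}$, then $F(u)\le\int_\Omega(g-1)^2\dd x+2\int_\Omega\Delta v\dd x$.
\end{lemma}

\begin{proof}
On $\{v>u_g\}$ we have $\Delta v\ge g\ge\Delta u_g$. Testing with $(v-u_g)^+\in H_0^1(\Omega)$ shows that $w:=u_g-v\ge0$. Further, $\int\min(w/t,1)\Delta w\dd x\le0$ for $t>0$, and $t\downarrow0$ gives $\int\Delta w\dd x\le0$. Now use \eqref{eq:comp}.
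\end{proof}

\begin{lemma}\label{lem:notone}
On no component $U$ of $\Omega\setminus\{u=|\nabla u|=0\}$ is $\Delta u\equiv1$.
\end{lemma}

\begin{proof}
The functions $u$ and $\nabla u$ are continuous, lie in $H^1(\Omega)$, and vanish on $\Omega\cap\partial U$. Truncation shows that $v:=u1_U\in H^2(\Omega)$. Let $\xi\in C^2(\overline\Omega)$ vanish on $\partial\Omega$. For small $|t|$ the function $u+t\xi v\in\N$ has the same zero set as $u$, so $\int\Delta u\,\Delta(\xi v)\dd x=0$. If $\Delta u\equiv1$ in $U$, this reads
\[
0=\int_\Omega\Delta(\xi v)\dd x=\int_{\partial\Omega}v\,\partial_\nu\xi\dd\Ha^{n-1}.
\]
As $\xi$ is arbitrary, $v\in H^1_0(\Omega)$. Then $u-v\in\N$ and $F(u-v)<F(u)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:first}
One has $u\ge0$ and $k\ge0$. If $\phi\in H^2\cap H^1_0(\Omega)$ satisfies $\phi\ge0$ a.e.\ on $K$, then
\[
\Lambda(\phi):=-\int_\Omega f\,\Delta\phi\dd x\ge0 .
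\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:comp} with $v=u$ and $g=f$, compared with \eqref{eq:cal}, gives $\int_{\{u<0\}}(\Delta u-1)^2\dd x\le0$. If $\{u<0\}$ were nonempty, the harmonic function $\Delta u$ would equal $1$ on a whole component $U$ as in Lemma~\ref{lem:notone}. So $u\ge0$. In particular \eqref{eq:pde} holds, $u=u_f$, and $F(u)=\int k^2\dd x+2\int\Delta u\dd x$.

Let $t>0$ and $0\le\theta\in L^2(\Omega)$. The choice $v=u$, $g=f-t\theta$ gives $\int k^2\le\int(k+t\theta)^2$, whence $k\ge0$. Finally take $v=u-t\phi$ and $g=f-t\Delta\phi$. This is admissible because $\{v>0\}\subset\Omega_+$ up to a null set. We obtain
\[
\int_\Omega k^2\dd x\le\int_\Omega(k+t\Delta\phi)^2\dd x-2t\int_\Omega\Delta\phi\dd x .
\]
Divide by $t$ and let $t\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
Taking $0\le\phi\in C_c^\infty(\Omega)$ in Lemma~\ref{lem:first} shows that $k$ is subharmonic. Taking $\phi$ with $-\Delta\phi=\theta\ge0$ shows that $f\ge0$. In $\Omega_+$ the function $k$ is harmonic and nonnegative, hence positive by Lemma~\ref{lem:notone}. If $\varphi\ge c>0$, then $u\ge c-T$, where $T\in C(\overline\Omega)$ solves $-\Delta T=1$ and vanishes on $\partial\Omega$. So $K$ stays away from $\partial\Omega$.
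\end{proof}

From now on $k$ denotes the upper semicontinuous representative, and $\mu:=\Delta k$. Being bounded and subharmonic, $k$ lies in $H^1_{\operatorname{loc}}(\Omega)$. The measure $\mu\ge0$ is supported in $K$, lies in $H^{-1}_{\operatorname{loc}}(\Omega)$, and does not charge polar sets. Sobolev functions are integrated against $\mu$ through their quasicontinuous representatives. If $\phi$ is as in Lemma~\ref{lem:first} and $\eta\in C_c^\infty(\Omega;[0,1])$, then $\Lambda((1-\eta)\phi)\ge0$, and so
\begin{equation}\label{eq:Lmu}
\Lambda(\phi)\ge\Lambda(\eta\phi)=\int_\Omega\eta\phi\dd\mu .
\end{equation}

We may assume that $\Gamma\ne\emptyset$. Then $f\not\equiv0$, for otherwise $u\not\equiv0$ would be a nonnegative harmonic function with a zero. Being superharmonic, $f$ is locally bounded below by a positive constant. The standard growth estimates for the obstacle problem \cite{Ca,PSU} therefore apply. Locally uniformly in $x_0\in\Gamma$, for small $r$,
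\begin{equation}\label{eq:growth}
cr^2\le\sup_{B_r(x_0)}u\le Cr^2,\qquad\sup_{B_r(x_0)}|\nabla u|\le Cr .
\end{equation}
The lower bound holds at every $x_0\in\overline{\Omega_+}$, with $c=\frac1{2n}\inf_{B_r(x_0)}f$.

\section{A stability inequality and first consequences}

We abbreviate $[\eta,h]:=2\nabla\eta\cdot\nabla h+h\Delta\eta$, so that $\Delta(\eta h)=\eta\Delta h+[\eta,h]$.

\begin{lemma}[Stability]\label{lem:stab}
For $\eta\in C_c^\infty(\Omega;[0,1])$ and $s\in\R$ there is $w\in H^1_0(\Omega)$ with
\[
w\ge-u-s\eta k,\qquad-\Delta w\ge s\eta\mu-1_K,\qquad\int_\Omega|\nabla w|^2\dd x\le|s|^3\int_\Omega[\eta,k]^2\dd x .
\]
In particular, for $s>0$ and $0\le\zeta\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:stab}
s\int_\Omega\eta\zeta\dd\mu-\int_K\zeta\dd x\le s^{3/2}\,\|\nabla\zeta\|_{L^2}\,\|[\eta,k]\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\psi:=s[\eta,k]\in L^2(\Omega)$, $g:=f+\psi$ and $\lambda:=\lambda_g$. Then $\Delta(u_g-u)=\psi+1_K-\lambda$. Since $f+k=1$ and $k=0$ a.e.\ on $K$,
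\[
\int_\Omega\Delta(u_g-u)\dd x=-\Lambda(u_g-u)+\int_\Omega k(\psi-\lambda)\dd x .
\]
Inserting this into \eqref{eq:comp} gives $2\Lambda(u_g-u)+2\int k\lambda\dd x\le\int\psi^2\dd x$. On $K$ we have $u_g-u=u_g\ge0$, so \eqref{eq:Lmu} yields
\begin{equation}\label{eq:second}
\int_\Omega\eta u_g\dd\mu+\int_\Omega k\lambda\dd x\le\frac{s^2}2\int_\Omega[\eta,k]^2\dd x .
\end{equation}
Now let $w:=u_g-u-s\eta k$. Then $-\Delta w=\lambda-1_K+s\eta\mu$, which gives the first two properties, and
\[
\int_\Omega|\nabla w|^2\dd x=\int_\Omega w\lambda\dd x-\int_Kw\dd x+s\int_\Omega\eta w\dd\mu .
\]
Where $\lambda\neq0$ we have $w=-u-s\eta k\le|s|k$. Almost everywhere on $K$ we have $w=u_g\ge0$. Finally, $sw=su_g-s^2\eta k\le|s|u_g$ holds $\mu$-a.e. So the right-hand side is at most $|s|$ times the left-hand side of \eqref{eq:second}. Testing the differential inequality for $w$ with $\zeta$ gives \eqref{eq:stab}.
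\end{proof}

\subsection{Decay of $k$ at the free boundary}

Let $E_j:=\{x\in\Gamma:\sup_{B_r(x)}k>r^{1/4}\mbox{ for }r=2^{-j}\}$. Let $\Sigma_0$ be the Borel set of points lying in infinitely many $E_j$. At every $x_0\in\Gamma\setminus\Sigma_0$ we have
\begin{equation}\label{eq:holder}
k(x)\le C|x-x_0|^{1/4}.
\end{equation}

\begin{lemma}\label{lem:sigma0}
If $n\ge4$, then $\Ha^{n-3}(\Sigma_0)=0$. If $n\le3$, then $\Sigma_0=\emptyset$ and the constant in \eqref{eq:holder} is locally uniform. In either case $\Sigma_0$ is polar.
\end{lemma}

\begin{proof}
Fix a compact set $D\subset\Omega$ and a cut-off $\eta$ with $\eta=1$ near $D$. Let $d:=\max(n-3,0)$, and let $m$ be a measure on $D$ with $m(B_\rho(x))\le\rho^d$ for all balls. Write $A_\rho w(x):=\fint_{B_\rho(x)}w$. For $w\in H^1_0(\Omega)$, extended by zero, the Poincar\'e inequality and Fubini's theorem give
\[
\|A_\rho w-A_{2\rho}w\|^2_{L^2(m)}\le C\rho^{2-n+d}\|\nabla w\|_{L^2}^2 .
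\]
Let $r=2^{-j}$ with $j$ large. Since $d\le n-2$, summation over dyadic $\rho$ yields
\begin{equation}\label{eq:trace}
\|A_{2r}w\|^2_{L^2(m)}\le Cj^2r^{2-n+d}\|\nabla w\|^2_{L^2}.
\end{equation}
Take $w$ from Lemma~\ref{lem:stab} with $s=-Mr^{7/4}$, so that $\|\nabla w\|_{L^2}^2\le CM^3r^{21/4}$. For $x\in E_j\cap D$ subharmonicity gives $A_{2r}k(x)\ge2^{-n}r^{1/4}$. By \eqref{eq:growth}, for a large fixed $M$,
\[
A_{2r}w(x)\ge2^{-n}Mr^2-Cr^2\ge r^2 .
\]
Hence \eqref{eq:trace} shows that $m(E_j)\le Cj^2r^{d-n+13/4}\le Cj^22^{-j/4}$, with $C$ independent of $m$. So $m(\Sigma_0)=0$, and for $n\ge4$ Frostman's lemma gives the claim. For $n\le3$ we may take for $m$ any Dirac mass in $D$, and find that $E_j\cap D=\emptyset$ for large $j$.
\end{proof}

\subsection{A lower bound for $k$}

In $\Omega_+$ we have $\Delta\partial_eu=-\partial_ek$ and $\Delta k=0$. Therefore, for all $a,e\in\R^n$,
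\begin{equation}\label{eq:harm}
\partial_eu+\tfrac12\big((x-a)\cdot e\big)\,k\quad\mbox{is harmonic in }\Omega_+ .
\end{equation}

\begin{lemma}\label{lem:mp}
Let $a\in\Omega_+$ and $\overline{B_\rho(a)}\subset\Omega$, and let $f\ge c_0>0$ in this ball. Let $A,B\in\R$ and $|e|=1$. If
\[
v:=A\,\partial_eu+\Big(B+\frac A2(x-a)\cdot e\Big)k-u\ge-\frac{c_0\rho^2}{2n}\qquad\mbox{on }\Omega_+\cap\partial B_\rho(a),
\]
then $A\,\partial_eu(a)+Bk(a)\ge u(a)$.
\end{lemma}

\begin{proof}
The function $v+\frac{c_0}{2n}|x-a|^2$ is bounded and superharmonic in $\Omega_+\cap B_\rho(a)$. By \eqref{eq:holder} its boundary limits are nonnegative outside the polar set $\Sigma_0$. By the extended maximum principle it is nonnegative at $a$.
\end{proof}

Let $a$ range in a compact subset of $\Omega$ and fix a small $\rho$. On the compact part of $\Omega_+$ where $u+|\nabla u|\ge c_0\rho^2/(2n)$, the function $k$ has a positive lower bound. So Lemma~\ref{lem:mp} applies with $A=1$, every $e$, and a large $B$. Together with \eqref{eq:growth} this gives, locally uniformly,
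\begin{equation}\label{eq:lower}
|\nabla u|\le Ck,\qquad\qquad\sup_{B_r(x_0)}k\ge cr\quad\mbox{for }x_0\in\Gamma .
\end{equation}

\section{Blow-ups and regular points}\label{sec:blow}

In this section $x_0\in\Gamma\setminus\Sigma_0$. We translate $x_0$ to the origin and set $u_r(x):=r^{-2}u(rx)$. Let $\mathscr P$ be the set of nonnegative quadratic forms $p$ with $\Delta p=1$.

\begin{lemma}\label{lem:blow}
Either $u_r\to\frac12((x\cdot e)^+)^2$ in $C^1_{\operatorname{loc}}$ along some sequence $r\to0$, or $u_r\to\frac12(x\cdot e)^2$ in $C^1_{\operatorname{loc}}$ as $r\to0$. Here $e$ is a unit vector. In the second case, for every $p\in\mathscr P$ and small $r$,
\begin{equation}\label{eq:monneau}
r\mapsto\int_{\partial B_1}(u_r-p)^2\dd\Ha^{n-1}+Cr^{1/4}\quad\mbox{is nondecreasing},
\end{equation}
where $C$ depends only on $n$ and the constants in \eqref{eq:growth} and \eqref{eq:holder}.
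\end{lemma}

\begin{proof}
\textbf{Step 1.} Homogeneity and uniqueness. By \eqref{eq:pde}, \eqref{eq:growth} and \eqref{eq:holder}, the $u_r$ subconverge in $C^1_{\operatorname{loc}}$ to nontrivial solutions $u_0\ge0$ of $\Delta u_0=1_{\{u_0>0\}}$. Put
\[
W[v]:=\int_{B_1}(|\nabla v|^2+2v)-2\int_{\partial B_1}v^2,\qquad q_r:=x\cdot\nabla u_r-2u_r .
\]
Since $q_r=0$ on $\{u_r=0\}$, integration by parts gives
\[
\frac{\mathrm d}{\mathrm dr}W[u_r]=\frac2r\int_{\partial B_1}q_r^2+\frac2r\int_{B_1}q_r\,k(r\,\cdot)\ge\frac2r\int_{\partial B_1}q_r^2-Cr^{-3/4}.
\]
So every limit $u_0$ is $2$-homogeneous. By the classification of homogeneous solutions \cite{Ca,We}, $u_0$ is either of the form $\frac12((x\cdot e)^+)^2$ or belongs to $\mathscr P$.

Assume that the first form never occurs. Then $W[u_r]\to W[p]$, a value that is the same for all $p\in\mathscr P$. With $v_r:=u_r-p$ one has
\[
W[u_r]-W[p]=\int_{B_1}|\nabla v_r|^2-2\int_{\partial B_1}v_r^2,\qquad v_r\Delta v_r=-v_r\,k(r\,\cdot)+p\,1_{\{u_r=0\}} .
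\]
Consequently
\[
\frac r2\frac{\mathrm d}{\mathrm dr}\int_{\partial B_1}v_r^2=W[u_r]-W[p]+\int_{B_1}v_r\Delta v_r\ge-Cr^{1/4}.
\]
This is \eqref{eq:monneau}. It shows that $u_r$ converges to a single $p\in\mathscr P$.

\textbf{Step 2.} The limit $p$ has rank one. Suppose that $Z:=\{p=0\}$ has dimension at most $n-2$. Let $\omega(r):=\sup_{B_r}k$, so that $cr\le\omega(r)\le Cr^{1/4}$ for $r\le r_0$. The function $G(t):=\max(t^2,t^{1/8})$ satisfies $G(st)\le G(s)G(t)$. For small $\rho$ the supremum of $\omega(r)/G(r/\rho)$ over $(0,r_0]$ is finite and at least $c\rho$. Choose $r=r(\rho)$ at which half of this supremum is attained. Then $r^2\le C\rho$, and
\[
\omega(tr)\le2G(t)\,\omega(r)\qquad\mbox{whenever }tr\le r_0 .
\]
As $\rho\to0$, the functions $k(r\,\cdot)/\omega(r)$ therefore subconverge, locally uniformly off $Z$, to a function $\kappa$ that is harmonic off $Z$ and satisfies $0\le\kappa\le2G(|x|)$. Since $Z$ is polar, $\kappa$ extends harmonically to $\R^n$. It vanishes at the origin, so $\kappa\equiv0$. But subharmonicity gives $\omega(r)\le C\int_{B_2}k(r\,\cdot)\dd x$, which contradicts dominated convergence.
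\end{proof}

\begin{lemma}\label{lem:regular}
In the first case of Lemma~\ref{lem:blow} the point $x_0$ is regular.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Lipschitz regularity. Let the limit be $u_0=\frac12(x_n^+)^2$. For unit vectors $e$ with $e\cdot e_n\ge\frac12$ we have $2\partial_eu_0-u_0\ge0$ in $B_2$. Choose $r$ such that $u_r$ is close to $u_0$ in $C^1(B_2)$ and $k(r\,\cdot)$ is small in $B_2$. Lemma~\ref{lem:mp} applies equally to the pair $u_r$, $k(r\,\cdot)$. With $\rho=1$, $c_0=\frac12$, $A=2$ and $B=-1$ it gives
\begin{equation}\label{eq:mono}
2\,\partial_eu_r\ge u_r+k(r\,\cdot)\qquad\mbox{in }B_1\cap\{u_r>0\}.
\end{equation}
Hence, near $0$, the set $\Omega_+$ is the region above a Lipschitz graph. At its boundary points $K$ has positive density. Since $k$ is upper semicontinuous, is the limit of its averages, and vanishes a.e.\ on $K$, it vanishes continuously on this graph.

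\textbf{Step 2.} Smoothness. By \eqref{eq:harm} the functions $w_i:=\partial_iu+\frac12x_ik$ are harmonic in $\Omega_+$, and they vanish on the graph. By the boundary Harnack principle in Lipschitz domains \cite{CS}, the quotients $w_i/k$ are of class $C^{0,\alpha}$ up to $\Gamma$. So are the quotients $\partial_iu/k=w_i/k-x_i/2$, and $\partial_nu/k\ge c>0$ by \eqref{eq:mono}. Thus $\partial_iu/\partial_nu\in C^{0,\alpha}$. The level sets $\{u=t\}$ are then uniformly $C^{1,\alpha}$-graphs, and $\Gamma\in C^{1,\alpha}$. In a $C^{m,\alpha}$-domain, $m\ge1$, such quotients of harmonic functions are of class $C^{m,\alpha}$ up to the boundary \cite{DS}. So $\Gamma\in C^{m,\alpha}$ implies $\Gamma\in C^{m+1,\alpha}$. Hence $\Gamma$, $k$ and $u$ are smooth, and $D^2u=\nu\otimes\nu$ on $\Gamma$, where $\nu$ is the normal pointing into $\Omega_+$.

\textbf{Step 3.} Analyticity. Center the coordinates at a point of the graph, with $\nu(0)=e_n$. On $\Gamma$ we have $\partial_\nu w_n=\nu_n+\frac12x_n\partial_\nu k$. So $y=(x',w_n)$ are harmonic coordinates that map $\Omega_+$ locally onto $\{y_n>0\}$. The functions $X(y):=x_n$ and $Y(y):=k$ solve
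\[
a^{ij}(\nabla X)\,\partial_{ij}X=a^{ij}(\nabla X)\,\partial_{ij}Y=0\qquad\mbox{in }\{y_n>0\},
\]
where $a^{ij}=\nabla_xy_i\cdot\nabla_xy_j$ depends analytically on $\nabla X$. The boundary conditions on $\{y_n=0\}$ are
\[
Y=0,\qquad\partial_nX=(1+|\nabla'X|^2)\big(1-\tfrac12X\partial_nY\big).
\]
At the origin $X=0$ and $\nabla X=e_n$. The principal part of the linearisation there is the Neumann problem for $X$ and the Dirichlet problem for $Y$, both for the Laplacian. Smooth solutions of analytic elliptic systems with analytic coercive boundary conditions are analytic up to the boundary, see \cite{KNS} and \cite[Chapter 6]{Mor}. So $\Gamma=\{x_n=X(x',0)\}$ is analytic.
\end{proof}

Let $\Sigma_1$ be the set of points of $\Gamma\setminus\Sigma_0$ at which the second case of Lemma~\ref{lem:blow} occurs. We have shown that $\Sigma\subset\Sigma_0\cup\Sigma_1$.

\section{The singular set}\label{sec:sing}

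Let $0\in\Sigma_1$ with blow-up $p=\frac12x_n^2$. Put $L:=\{x_n=0\}$, $y:=|x_n|$ and $v:=u-p$. Then
\begin{equation}\label{eq:v}
\Delta v=-k-1_K,\qquad v=o(|x|^2),\qquad v=u\ge0\mbox{ on }L .
\end{equation}
On $K$ we have $x_n=o(|x|)$. So there is $r_0>0$ with $\overline{B_{2r_0}}\subset\Omega$ and
\begin{equation}\label{eq:cone}
K\cap B_{2r_0}\subset\mathcal C:=\{y\le|x'|/\sqrt{2n}\}.
\end{equation}

\subsection{Sharp decay estimates}

\begin{lemma}\label{lem:cubic}
There is $C$, depending only on $n$, $r_0$ and $\sup_{B_{2r_0}}u$, such that for $\rho\le r_0$
\[
|K\cap B_\rho|\le C\rho^{n+1},\qquad\mu(B_\rho)\le C\rho^{n-1},\qquad\int_{L\cap B_{r_0}}\frac{u}{|x'|^{n+2}}\dd x'\le C .
\]
Moreover, $k\le C|x|$ near $0$, and $\int_{L\cap B_{r_0}}k\,|x'|^{-n}\dd x'<\infty$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Test functions. Let $P(x',y):=y\,(|x'|^2+y^2)^{-n/2}$, which is harmonic. For $y\ge0$ and $x\neq0$ define
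\[
\Phi:=\int_0^\infty e^{-t/\rho}P(x',y+t)\dd t,\qquad\Psi:=\Delta'\Phi=-\Phi_{yy},\qquad\Xi:=\tfrac12(\Phi-y\Phi_y),
\]
where $\Delta'$ is the Laplacian in $x'$. We regard them as even functions of $x_n$. For $y>0$ the functions $\Phi$ and $\Psi$ are harmonic. Integration by parts in $t$ gives $\Phi_y=\Phi/\rho-P$, and so $\Psi_y=\Psi/\rho$ on $L\setminus\{0\}$. Also $\Xi_y=\frac12y\Psi$. Hence in $\R^n\setminus\{0\}$, in the sense of distributions,
\begin{equation}\label{eq:tests}
\Delta\Psi=\frac2\rho\,\Psi\,\Ha^{n-1}|_L,\qquad\Delta\Xi=\Psi .
\end{equation}

\textbf{Step 2.} Signs. With $R:=|(x',y+t)|$ one has
\[
P(x',y+t)-yP_y(x',y+t)=tR^{-n}+ny(y+t)^2R^{-n-2}.
\]
So $\Xi\ge0$ everywhere, and $\Xi\ge c\rho^{2-n}$ in $B_\rho$. Differentiating $\Phi_y=\Phi/\rho-P$ gives
\[
\Psi=P_y+\frac P\rho-\frac\Phi{\rho^2}=\frac1{\rho^2}\int_0^\infty e^{-t/\rho}\big\{P(x',y)+tP_y(x',y)-P(x',y+t)\big\}\dd t .
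\]
As a function of $y$, $P$ is increasing and concave on $[0,|x'|/\sqrt{n-1}]$, and decreasing afterwards. So the curly bracket is nonnegative for $x\in\mathcal C$. In $\mathcal C$ we have $P_y\ge c|x|^{-n}$, so the bracket is also at least $ct|x|^{-n}-C|x|^{1-n}$. Hence $\Psi\ge0$ in $\mathcal C$ and $\Psi\ge c\rho^{-n}$ in $\mathcal C\cap B_\rho$. On $L$ the bracket equals $t(|x'|^{-n}-(|x'|^2+t^2)^{-n/2})$. Thus $\rho^{-2}\Psi\to3n|x'|^{-n-2}$ on $L\setminus\{0\}$ as $\rho\to0$.

\textbf{Step 3.} An identity. Let $\chi\in C_c^\infty(B_{2r_0}\setminus\overline{B_{\eps/2}};[0,1])$ be a standard cut-off with $\chi=1$ on $B_{r_0}\setminus B_\eps$. Test \eqref{eq:v} with $\chi\Psi$, test $\Delta k=\mu$ with $\chi\Xi$, and use \eqref{eq:tests}. The terms $\int\chi k\Psi\dd x$ cancel, and we find
\begin{equation}\label{eq:id}
\frac2\rho\int_L\chi\Psi u\dd x'+\int_K\chi\Psi\dd x+\int\chi\Xi\dd\mu=\int k\,[\chi,\Xi]\dd x-\int v\,[\chi,\Psi]\dd x .
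\end{equation}
By \eqref{eq:cone} and Step 2 all integrands on the left are nonnegative. On $B_{2r_0}\setminus B_{r_0}$ the function $\Phi$ and its derivatives are $O(\rho)$, so this annulus contributes at most $C\rho$ to the right-hand side. Near the origin and for fixed $\rho$ we have $|D^j\Phi|\le C|x|^{2-n-j}$ for $j\ge1$, and $|\Phi|\le C|x|^{2-n}|\log|x||$. By $v=o(|x|^2)$ and \eqref{eq:holder}, the contribution of $B_\eps$ tends to $0$ with $\eps$. So the left-hand side of \eqref{eq:id}, with $\chi$ replaced by $1_{B_{r_0}}$, is at most $C\rho$. Step 2 gives the first two estimates, and Fatou's lemma gives the third.

\textbf{Step 4.} The estimates for $k$. Since $k(0)=0$, we have
\[
\fint_{\partial B_r}k=c_n\int_0^r\mu(B_s)s^{1-n}\dd s\le Cr,
\]
and so $k\le C|x|$. It follows that $\fint_{B_r}|\Delta v|^n\le\fint_{B_r}|\Delta v|\le Cr$. We now use the pointwise Schauder estimate \cite[Chapter 8]{CC}: if $(\fint_{B_r}|\Delta v|^n)^{1/n}\le Cr^\alpha$ for small $r$, where $0<\alpha<1$, then $v$ differs from a quadratic polynomial by $O(|x|^{2+\alpha})$. Thus $|v|\le C|x|^{2+1/n}$, and $y\le C|x|^{1+1/(2n)}$ on $K$. Summing over dyadic annuli, we get $\int_{B_{2r_0}}P\dd\mu<\infty$. Testing $\Delta k=\mu$ with $\chi P$ yields
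\[
2\int_L\chi k\,|x'|^{-n}\dd x'=\int\chi P\dd\mu-\int k\,[\chi,P]\dd x .
\]
The right-hand side stays bounded as $\eps\to0$, because $k\le C|x|$.
\end{proof}

\subsection{The shape of the flat set at a singular point}

Let $k_r(x):=k(rx)/r$ and $\delta_r:=r^{-1}1_K(rx)\dd x$. By Lemma~\ref{lem:cubic}, for $R\le r_0/r$,
\begin{equation}\label{eq:mass}
\int_{B_R}k_r\dd x+\delta_r(B_R)\le CR^{n+1}.
\end{equation}

\begin{lemma}\label{lem:rank}
Every sequence $r\to0$ has a subsequence along which $\delta_r\rightharpoonup Q\,\Ha^{n-1}|_L$, where $Q$ is a nonnegative quadratic form on $L$ of rank at least two.
\end{lemma}

\begin{proof}
\textbf{Step 1.} The limit of $k_r$. By Caccioppoli's inequality, along a subsequence $k_r\to\kappa$ weakly in $H^1_{\operatorname{loc}}$. Also $\delta_r\rightharpoonup\delta$, a measure supported in $L$. The function $\kappa\ge0$ is harmonic off $L$. Its trace on $L$ vanishes, since
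\[
\int_{L\cap B_R}k_r\dd x'\le R^n\int_{L\cap B_{rR}}k\,|x'|^{-n}\dd x'\to0 .
\]
Hence $\kappa=a_+x_n^++a_-x_n^-$. By \eqref{eq:lower} we have $\kappa\ge c|x_n|$. So $\Delta k_r\rightharpoonup a\,\Ha^{n-1}|_L$ with $a:=a_++a_->0$. Finally, $\Delta k_r^2\ge2|\nabla k_r|^2$ while $\Delta\kappa^2=2|\nabla\kappa|^2$. Testing with nonnegative cut-offs shows that $k_r\to\kappa$ strongly in $H^1_{\operatorname{loc}}$.

\textbf{Step 2.} The limit of $\delta_r$. Let $\theta\in C_c^\infty(L)$ and let $\partial^\gamma$ be a derivative of order three in $x'$. Let $\Theta$ be the Poisson integral of $\partial^\gamma\theta$, extended evenly in $x_n$. Then
\[
|\Theta|\le C(1+|x|)^{-n-2},\qquad|\nabla\Theta|\le C(1+|x|)^{-n-3},\qquad\Delta\Theta=2\Theta_y\,\Ha^{n-1}|_L .
\]
Fix $\chi\in C_c^\infty(B_{r_0})$ with $\chi=1$ near $0$, and test \eqref{eq:v} with $r^{-n-1}\chi(x)\Theta(x/r)$:
\[
-\int\chi(rx)\,\Theta(x)\,(k_r\dd x+\mathrm d\delta_r)=2r^{-n-2}\int_L\chi(x')\,\Theta_y(x'/r)\,u(x')\dd x'+O(r).
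\]
The first term on the right is bounded by $C\int_{L\cap B_{r_0}}u\,|x'|^{-n-2}\frac r{r+|x'|}\dd x'$, which tends to $0$ by Lemma~\ref{lem:cubic}. On the left, \eqref{eq:mass} controls the tails. So $\int\Theta\kappa\dd x+\int\partial^\gamma\theta\dd\delta=0$. The first integral vanishes because $\kappa$ is independent of $x'$. Hence $\delta=Q\,\Ha^{n-1}|_L$ with a polynomial $Q\ge0$ of degree at most two. By \eqref{eq:mass} we have $Q(0)=0$, so $Q$ is a quadratic form.

\textbf{Step 3.} The rank. Let $\eta,\zeta\in C_c^\infty(\R^n;[0,1])$ and $s>0$. Apply \eqref{eq:stab} to $\eta(\cdot/r)$, $\zeta(\cdot/r)$ and $sr^2$, divide by $r^{n+1}$, and pass to the limit:
\begin{equation}\label{eq:limit}
\int_L\zeta\,(sa\eta-Q)\dd x'\le s^{3/2}\,\|\nabla\zeta\|_{L^2}\,\|[\eta,\kappa]\|_{L^2}.
\end{equation}
Suppose that $Q=qx_1^2$ after a rotation of $L$, with $q\ge0$. Write $z=(x_1,x_n)$ and $x''=(x_2,\dots,x_{n-1})$. For small $\tau>0$ choose
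\[
s=\frac{(q+1)\tau^2}a,\qquad\zeta=\zeta_1\Big(\frac z\tau\Big)\zeta_2(x''),\qquad\eta=\eta_1\Big(\frac{\log|z|}{\log\tau}\Big)\eta_2(x'').
\]
Here $\zeta_1$ is supported in the unit disc with $\zeta_1(0)=1$, and $\eta_2=1$ on the support of $\zeta_2\not\equiv0$. Further, $\eta_1=0$ on $(-\infty,\frac12]$ and $\eta_1=1$ on $[1,\infty)$. For $n=2$ the factors $\zeta_2,\eta_2$ are omitted. The left-hand side of \eqref{eq:limit} is at least $c\tau^3$, and $\|\nabla\zeta\|_{L^2}\le C$. Since $\kappa\le C|z|$,
\[
\|[\eta,\kappa]\|^2_{L^2}\le\frac C{\log^2\tau}\int_{\tau\le|z|\le\sqrt\tau}\frac{\mathrm dz}{|z|^2}+C\tau\le\frac C{|\log\tau|}.
\]
So \eqref{eq:limit} gives $c\tau^3\le C\tau^3|\log\tau|^{-1/2}$, which is false for small $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
If $n=2$, then $L$ is a line, so Lemma~\ref{lem:rank} shows that $\Sigma_1=\emptyset$. By Lemma~\ref{lem:sigma0}, $\Sigma=\emptyset$.

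Let $n\ge3$. By Lemma~\ref{lem:cubic}, $\Sigma_1$ is the union over $M\in\mathbb N$ of the sets
\[
\Sigma_1^M:=\{x\in\Sigma_1:|K\cap B_\rho(x)|\le M\rho^{n+1}\mbox{ for all }\rho\le1/M\}.
\]
Let $0\in\Sigma^M_1$, and let $r_j\to0$ be a subsequence as in Lemma~\ref{lem:rank}. If $x_j\in\Sigma_1^M$ and $x_j/r_j\to\xi$, then $\xi\in L$ and $\int_{L\cap B_s(\xi)}Q\dd x'\le Ms^{n+1}$ for all $s>0$. So $\xi$ lies in the kernel of $Q$, a subspace of dimension at most $n-3$.

Consequently, for every $x\in\Sigma_1^M$, every $\eps>0$ and all sufficiently small $r$, the set $\Sigma_1^M\cap B_r(x)$ lies within distance $\eps r$ of some $(n-3)$-plane through $x$. A set with this property has Hausdorff dimension at most $n-3$, see \cite[Section 7]{FRS}. With Lemma~\ref{lem:sigma0} we obtain $\dim_\Ha\Sigma\le n-3$.

Let $n=3$. Then $Q$ is positive definite, so every point of $\Sigma_1^M$ is isolated in $\Sigma_1^M$. Moreover, $\Sigma=\Sigma_1$, and the constant in \eqref{eq:monneau} is locally uniform. Let $x_0\in\Sigma$ have the blow-up $p_0$, and let $\eps>0$. Choose $r_0$ such that the expression in \eqref{eq:monneau}, with $p=p_0$ and $r=2r_0$, is less than $\eps^2$. By continuity this remains true at all $x\in\Sigma$ near $x_0$. At such points all rescalings $u_r$ with $r\le2r_0$ are then $\eps$-close to $p_0$ in $L^2(\partial B_1)$, hence $2\eps$-close to their own limit. They are also uniformly Lipschitz. So for small $\eps$ the inclusion \eqref{eq:cone} holds at all these points with the same $r_0$. By Lemma~\ref{lem:cubic} they belong to a single $\Sigma_1^M$. Thus $x_0$ is isolated in $\Sigma$.

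Finally, on the regular set $\mu=|\nabla k|\,\Ha^{n-1}$. There $|\nabla k|\ge c>0$ locally uniformly in $\Omega$, by \eqref{eq:lower} and $D^2u=\nu\otimes\nu$. Since $\Ha^{n-1}(\Sigma)=0$, we get $\Ha^{n-1}(\Gamma\cap D)\le C\mu(D)<\infty$.
\end{proof}

\section{A singular minimiser in dimension three}\label{sec:example}

Let $n=3$, $B^\pm:=B_1(\pm e_3)$ and $S^\pm:=\overline{B_\eps(\pm e_3)}$, and let $\Omega:=B_R(0)\setminus(S^+\cup S^-)$. In $B^\pm\setminus S^\pm$ put $r:=|x\mp e_3|$ and
\[
k:=\eps'\Big(\frac1r-1\Big),\quad\eps':=\frac\eps{1-\eps},\qquad u:=\int_r^1t^{-2}\int_t^1s^2(1-k(s))\dd s\dd t .
\]
On $K:=\Omega\setminus(B^+\cup B^-)$ put $u=k=0$. Then $u\in H^2(\Omega)$ satisfies \eqref{eq:pde}. For $\eps\le\frac13$ one has $c(1-r)^2/r\le u\le1/(3r)$ in $B^\pm\setminus S^\pm$. Furthermore $\Delta k=\eps'\sigma$, where $\sigma$ is the surface measure on $\partial B^+\cup\partial B^-$.

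\begin{theorem}\label{thm:example}
Let $R$ be a large fixed number and let $\eps$ be sufficiently small. Then $u$ is the unique minimiser of $F$ on $\N$ with datum $\varphi=u\ge0$. Its free boundary is $\partial B^+\cup\partial B^-$, and the origin is a singular point.
\end{theorem}

\begin{proof}
Let $\tilde u$ be any minimiser, with the associated objects $\tilde k,\tilde\mu,\tilde K,\tilde\Lambda$. All constants below are independent of $\eps$.

\textbf{Step 1.} Behaviour at $\partial\Omega$. We have $|\{\tilde u>0\}|\le F(u)\le C$. As $\tilde k$ is subharmonic and $\tilde k\le1_{\{\tilde u>0\}}$ a.e., it follows that $\tilde k\le CR^{-3}$ for $\frac R3\le|x|\le\frac{2R}3$. In the same shell $\tilde u\le\frac13\sum_\pm|x\mp e_3|^{-1}\le C/R$, by the maximum principle. For large $R$ the lower bound in \eqref{eq:growth}, used in balls of radius one, forces $\tilde u=0$ on $\{|x|=R/2\}$. Hence $\tilde u$ and $\tilde k$ vanish for $|x|>R/2$.

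Near $\partial S^\pm$ we have $\tilde u>0$ by continuity. So $\tilde\Lambda(\phi)=0$ for all $\phi\in H^2\cap H^1_0(\Omega)$ supported there. By elliptic regularity $\tilde k$ is smooth up to $\partial S^\pm$ and equals $1$ on it. Thus $g:=\tilde k-k\in H^1_0(\Omega)$ and $\Delta g=\tilde\mu-\eps'\sigma$.

\textbf{Step 2.} Minimality. Since $\Delta(u-\tilde u)=g+1_{\tilde K}-1_K$, formula \eqref{eq:cal} gives
\[
0\le F(u)-F(\tilde u)=\int_\Omega g^2\dd x-2\tilde\Lambda(u-\tilde u)-2\int_K\tilde k\dd x .
\]
By \eqref{eq:Lmu} we conclude that
\begin{equation}\label{eq:ex1}
2\int_\Omega u\dd\tilde\mu+2\int_K\tilde k\dd x\le\int_\Omega g^2\dd x .
\end{equation}

\textbf{Step 3.} A reverse inequality. The negative part satisfies $g^-\le k$, so it lies in $H^1_0$ of the two annuli $B^\pm\setminus S^\pm$. There $\Delta g=\tilde\mu$. Test this equation with $(1-r^2)g^-$, and use $(1-r^2)k\le C\eps u$:
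\[
3\int(g^-)^2\dd x+\int(1-r^2)|\nabla g^-|^2\dd x=\int(1-r^2)g^-\dd\tilde\mu\le C\eps\int_\Omega u\dd\tilde\mu .
\]
The positive part, extended by zero, satisfies $-\Delta g^+\le\eps'\sigma$ in $\R^3$. Lemma~\ref{lem:app} in the appendix, applied to $g^+/\eps'$, gives $\int(g^+)^2\dd x\le C\eps\int_K\tilde k\dd x$. With \eqref{eq:ex1} we obtain $\int g^2\dd x\le C\eps\int g^2\dd x$. So $\tilde k=k$ for small $\eps$, and $\tilde u=u_{1-k}=u$.
\end{proof}

\begin{remark}
For $n\ge4$ extend $u$ constantly to $\Omega\times\mathbb T^{n-3}$, with periodic conditions in the new variables $x''$. For a competitor $v$, an expansion of $v-u$ in eigenfunctions shows that $\int\Delta'v\,\Delta''v\ge0$, where $\Delta'$ and $\Delta''$ act on the two factors. So $F(v)\ge\int_{\mathbb T^{n-3}}F(v(\cdot,x''))\dd x''$, and the extension is a Navier minimiser. Its singular set has dimension exactly $n-3$. We have not constructed such an example on a bounded domain of $\R^n$ for $n\ge4$.
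\end{remark}

\appendix
\section{An inequality for subsolutions near two touching balls}

We keep the notation of Section~\ref{sec:example} and put $K_0:=\R^3\setminus(B^+\cup B^-)$.

\begin{lemma}\label{lem:app}
If $0\le z\in H^1(\R^3)$ is supported in $B_R(0)$ and $-\Delta z\le\sigma$, then
\[
\int_{\R^3}z^2\dd x\le C(R)\int_{K_0}z\dd x .
\]
\end{lemma}

\begin{proof}
Put $\tau^5:=\int z^2\dd x$, $D:=\int_{K_0}z\dd x$ and $X:=\int|x|z^2\dd\sigma$. We may assume that $\tau>0$. The function $z$ is bounded by the Newtonian potential of $\sigma$, so $z\le C$. Since $\sigma(B_t(x))\le Ct^2$, we also have $z(x)\le\fint_{B_\tau(x)}z+C\tau\le C\tau$.

In $B^\pm$ the function $z$ lies below its Poisson integral. The Poisson kernel is at most $C|\xi-x|^{-2}$, and $\int_{\R^3}|\xi-x|^{-2}|\xi-y|^{-2}\dd\xi=C|x-y|^{-1}$. Moreover, $\int|x-y|^{-1}|y|^{-3/2}\dd\sigma(y)\le C|x|^{-1/2}$. So Schur's test gives
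\[
\int_{B^\pm}z^2\dd x\le C\iint\frac{z(x)z(y)}{|x-y|}\dd\sigma(x)\dd\sigma(y)\le CX .
\]
Therefore
\begin{equation}\label{eq:a1}
\tau^5\le C(X+D).
\end{equation}
Testing $-\Delta z\le\sigma$ with $|x|^2z^2$ yields
\begin{equation}\label{eq:a2}
\int|x|^2z|\nabla z|^2\dd x\le X+\int z^3\dd x\le C(X+D).
\end{equation}

Let $t(x):=x_3/|x|^2$, so that $K_0\setminus\{0\}=\{|t|\le\frac12\}$ and $|\nabla t|=|x|^{-2}$. The field $V:=|x|^3t\nabla t$ is homogeneous of degree zero, so $|\operatorname{div}V|\le C/|x|$. We have $|V|\le|x|/2$ in $K_0$. On $\partial K_0$ we have $V\cdot\nu=|x|/2$, where $\nu$ is the exterior normal. The divergence theorem for $z^2V$ and \eqref{eq:a2} give
\[
\frac X2\le C\int_{K_0}\frac{z^2}{|x|}\dd x+CD^{1/2}(X+D)^{1/2}.
\]
Split the last integral at $|x|=\theta\tau$, where $0<\theta<1$. Using $z\le C\tau$ and $|K_0\cap B_s|\le Cs^4$, we bound it by $C\theta^{-1}D+C\theta^3\tau^5$. By \eqref{eq:a1} and a small fixed $\theta$, we obtain $X\le CD$. Now \eqref{eq:a1} proves the claim.
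\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} H.\,W. Alt, L.\,A. Caffarelli, Existence and regularity for a minimum problem with free boundary, \emph{J. Reine Angew. Math.} \textbf{325} (1981), 105--144.
\bibitem{Ca} L.\,A. Caffarelli, The obstacle problem revisited, \emph{J. Fourier Anal. Appl.} \textbf{4} (1998), 383--402.
\bibitem{CC} L.\,A. Caffarelli, X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.
\bibitem{CS} L.\,A. Caffarelli, S. Salsa, \emph{A geometric approach to free boundary problems}, Amer. Math. Soc., 2005.
\bibitem{CW} C. Christof, G. Wachsmuth, On second-order optimality conditions for optimal control problems governed by the obstacle problem, arXiv:1906.09065.
\bibitem{DHN} G. De Philippis, J. Hirsch, M. Nahon, Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems, arXiv:2609.12180.
\bibitem{DS} D. De Silva, O. Savin, A note on higher regularity boundary Harnack inequality, \emph{Discrete Contin. Dyn. Syst.} \textbf{35} (2015), 6155--6163.
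\bibitem{DKV} S. Dipierro, A. Karakhanyan, E. Valdinoci, A free boundary problem driven by the biharmonic operator, \emph{Pure Appl. Anal.} \textbf{2} (2020), 875--942.
\bibitem{FRS} A. Figalli, X. Ros-Oton, J. Serra, Generic regularity of free boundaries for the obstacle problem, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{132} (2020), 181--292.
\bibitem{FS} A. Figalli, J. Serra, On the fine structure of the free boundary for the classical obstacle problem, \emph{Invent. Math.} \textbf{215} (2019), 311--366.
\bibitem{FrS} F. Franceschini, O. Savin, A note on the frequency gaps between integers in the thin obstacle problem, arXiv:2412.13425.
\bibitem{GM} H.-Ch. Grunau, M. M\"uller, A biharmonic analogue of the Alt-Caffarelli problem, \emph{Math. Ann.} \textbf{390} (2024), 5259--5297.
\bibitem{GM2} H.-Ch. Grunau, M. M\"uller, Global minimizers for a two-sided biharmonic Alt-Caffarelli problem, arXiv:2601.10297.
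\bibitem{KNS} D. Kinderlehrer, L. Nirenberg, J. Spruck, Regularity in elliptic free boundary problems I, \emph{J. Analyse Math.} \textbf{34} (1978), 86--119.
\bibitem{LN} J. Lamboley, M. Nahon, Boundary regularity of a fourth order Alt-Caffarelli problem and applications to the minimization of the critical buckling load, arXiv:2512.18626.
\bibitem{MP} F. Mignot, J.-P. Puel, Optimal control in some variational inequalities, \emph{SIAM J. Control Optim.} \textbf{22} (1984), 466--476.
\bibitem{Mo} R. Monneau, On the number of singularities for the obstacle problem in two dimensions, \emph{J. Geom. Anal.} \textbf{13} (2003), 359--389.
\bibitem{Mor} C.\,B. Morrey, \emph{Multiple integrals in the calculus of variations}, Springer, 1966.
\bibitem{Mu} M. M\"uller, On positivity of the biharmonic equation on 2D annuli with mixed Dirichlet-Navier boundary conditions, arXiv:2612.05636.
\bibitem{PSU} A. Petrosyan, H. Shahgholian, N. Uraltseva, \emph{Regularity of free boundaries in obstacle-type problems}, Amer. Math. Soc., 2012.
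\bibitem{Ro} J.-F. Rodrigues, \emph{Obstacle problems in mathematical physics}, North-Holland, 1987.
\bibitem{We} G.\,S. Weiss, A homogeneity improvement approach to the obstacle problem, \emph{Invent. Math.} \textbf{138} (1999), 23--50.
\end{thebibliography}

\end{document}
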